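\documentclass[12pt]{amsart}
\usepackage[top=3cm,bottom=3cm,left=3cm,right=3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{Theorem}{Theorem}
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Corollary}[Theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{Definition}[Theorem]{Definition}
\theoremstyle{remark}
\newtheorem{Example}[Theorem]{Example}

\newcommand{\Ext}{\mathrm{Ext}}
\newcommand{\MF}{\mathcal{MF}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\eps}{\varepsilon}

\title[The extremal length spectrum]{The extremal length spectrum determines a closed Riemann surface}
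\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that every closed Riemann surface of genus at least two is determined, up to conformal or anticonformal equivalence, by the set of extremal lengths of its simple closed curves. No marking, multiplicities or genericity are needed, and within a given genus a finite part of the set suffices. More precisely, all but a power-saving proportion of the curves share their extremal length only with their images under isomorphisms. The proof combines Pila--Wilkie counting with a local version of Royden's theorem.
\end{abstract}

\maketitle

\section{Introduction}

A closed Riemann surface $X$ of genus $g\geq2$ assigns two classical numbers to each essential simple closed curve: its hyperbolic length and its extremal length. Each defines a function on the vertex set $V(X)$ of the curve complex, and either function determines $X$. In the spirit of Kac's question about hearing a drum \cite{Kac66}, one would like to know how much of such a function can be forgotten.

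Tan and Yang \cite{TY25} compare a length function to a musical score. They show, for both kinds of length, that one may forget the pitches, provided one remembers which of any two disjoint curves is the longer. A spectrum forgets the opposite thing. It keeps the pitches, but does not say which curve produced which pitch. For hyperbolic length, Baik, Choi and Kim \cite{BCK20} proved that such a list determines a generic surface. In this paper we solve the problem for extremal length, and we do so for every surface.

Throughout, Riemann surfaces called $X$ or $Y$ are closed, connected and of genus at least two. An \emph{isomorphism} is a conformal or anticonformal homeomorphism, or equivalently an isometry of the hyperbolic metrics.

\begin{Definition}
The \emph{extremal length spectrum} of $X$ is the set of real numbers
\[
\E(X)=\{\Ext_X(\alpha):\alpha\in V(X)\}.
\]
Multiplicities are not recorded.
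\end{Definition}

Our first main result is that this set determines the surface.

\begin{Theorem}\label{thm:main1}
If $\E(X)=\E(Y)$, then $X$ and $Y$ are isomorphic.

Furthermore, for every $g\geq2$ and $\delta>0$ there is $R=R(g,\delta)$ with the following property. If $X$ and $Y$ have genus $g$, if $\min\E(X)\geq\delta$, and if
\[
\E(X)\cap[0,R]=\E(Y)\cap[0,R],
\]
then $X$ and $Y$ are isomorphic.
\end{Theorem}

The reason is that two different surfaces have almost no extremal lengths in common. In genus $g$, the number of curves of extremal length at most $L^2$ is comparable to $L^{6g-6}$. We show that far fewer take part in a coincidence.

\begin{Definition}
Fix $X$, $Y$ and $c>0$. A curve $\alpha\in V(X)$ is \emph{accidental} if there is $\beta\in V(Y)$ such that $\Ext_Y(\beta)=c\cdot\Ext_X(\alpha)$ and no isomorphism $X\to Y$ takes $\alpha$ to $\beta$.
\end{Definition}

Our second main result is the following estimate.

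\begin{Theorem}\label{thm:main2}
Let $X$ have genus $g$, let $Y$ have genus at most $g$, and let $c,\eps>0$. There is a constant $C$ such that for all $L\geq1$
\[
\#\{\alpha\in V(X):\alpha\text{ is accidental and }\Ext_X(\alpha)\leq L^2\}\leq C\cdot L^{6g-6-\frac12+\eps}.
\]
The constant can be chosen uniformly for $X$ and $Y$ in compact subsets of their moduli spaces.
\end{Theorem}

Thus we can recognize the surface when most of the notes are missing and the rest are transposed. Taking $Y=X$, we can also recognize almost every individual curve.

\begin{Corollary}\label{cor:main}
Let $X$ have genus $g$.

\emph{(1)} Let $A\subset V(X)$ satisfy
\[
\limsup_{L\to\infty}\frac{\log\#\{\alpha\in A:\Ext_X(\alpha)\leq L^2\}}{\log L}>6g-6-\frac12.
\]
If $Y$ has genus at most $g$ and $c\cdot\Ext_X(A)\subset\E(Y)$, then $c=1$ and $Y$ is isomorphic to $X$.

\emph{(2)} The set of extremal lengths of the non-separating curves, known only up to a common factor, determines $X$ up to isomorphism. The same holds for separating curves.

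\emph{(3)} For all but $O(L^{6g-6-\frac12+\eps})$ of the curves $\alpha$ with $\Ext_X(\alpha)\leq L^2$, the only curves on $X$ with the same extremal length as $\alpha$ are its images under isomorphisms $X\to X$.
\end{Corollary}

Let us describe the proof. Curves are integer points of the space of measured foliations, so coincidences are integer points of the hypersurface $\Ext_Y=c\cdot\Ext_X$ in $\MF(X)\times\MF(Y)$. We show that this hypersurface is definable in an o-minimal structure. By the method of Pila and Wilkie, many coincidences force it to contain a large algebraic piece, and this piece turns out to be the graph of a rational affine map. It remains to prove that a rational affine map which preserves extremal length on an open set of foliations, however small, comes from an isomorphism. This is Theorem \ref{thm:local}, a local version of Royden's theorem. The affine map gives isogenies between Prym varieties, the isogenies give an algebraic correspondence between the spaces of quadratic differentials, and we prove that the correspondence is a multiple of a linear isometry.

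\subsection*{Some remarks on history.}
The lengths of all closed geodesics determine a generic hyperbolic surface, by Wolpert \cite{Wol79}, but not every one, by Vign\'eras \cite{Vig80} and Sunada \cite{Sun85}. Buser and Courtois \cite{BC90} showed that a finite part of the Laplace spectrum determines the rest, given the genus and a lower bound for the injectivity radius. The second half of Theorem \ref{thm:main1} is modelled on their statement. Coincidences between hyperbolic lengths of simple curves were studied by McShane and Parlier \cite{MP08}. Generic rigidity of the simple length spectrum is proved in \cite{BCK20}; see also \cite{BLS26}, and \cite{ALLM22} for covers.

For extremal length, rigidity of the marked function follows from Kerckhoff's formula \cite{Ker80}, and rigidity of the associated oriented graph is due to Tan and Yang \cite{TY25}. The smallest element of $\E(X)$ is studied in \cite{FMV21}. We know of no earlier rigidity result for $\E(X)$ in genus at least two, even for generic surfaces.

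Playing point counting against functional transcendence is the strategy of Pila and Zannier \cite{PZ08}. The period geometry that we use goes back to Douady and Hubbard \cite{DH75} and to Hitchin \cite{Hit87}; see also Dumas \cite{Dum15}. Theorem \ref{thm:local} is related to the Torelli theorem of Biswas and G\'omez \cite{BG03}, which recovers a curve from its whole moduli space of Higgs bundles. Here we are given only the germ of a real function.

\subsection*{Outline of the paper.}
Section \ref{sec:pre} collects background on foliations, periods, monodromy and point counting. We prove the local Royden theorem in Subsection \ref{sub:local}, the definability of extremal length in Subsection \ref{sub:tame}, and Theorem \ref{thm:main2} in Subsection \ref{sub:count}. Theorem \ref{thm:main1} and Corollary \ref{cor:main} are deduced in Section \ref{sec:app}.

\section{Preliminaries}\label{sec:pre}

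Let $S$ be a closed oriented surface of genus $g\geq2$, and let $X$ be a point of its Teichm\"uller space $\mathcal T(S)$. We put
\[
n=3g-3,\qquad d=6g-6.
\]
A \emph{curve} is an isotopy class of essential simple closed curves. Objects attached to a second surface $Y$ carry a prime.

\subsection{Measured foliations and extremal length}

Let $Q(X)\cong\C^n$ be the space of holomorphic quadratic differentials on $X$, with the norm $\|q\|=\int_X|q|$. Let $F_q$ be the vertical foliation of $q$, with transverse measure $|\re\sqrt q|$. Then $F_{tq}=\sqrt t\,F_q$ for $t>0$. By Hubbard and Masur \cite{HM79} and Kerckhoff \cite{Ker80}, the map $q\mapsto F_q$ is a homeomorphism from $Q(X)$ onto the space $\MF(X)$ of measured foliations, the zero foliation included, and
\[
\Ext_X(F_q)=\|q\|.
\]
We regard $V(X)$ as a subset of $\MF(X)$. An isomorphism $h:X\to Y$ induces a real linear isometry $h_*:Q(X)\to Q(Y)$ with $F_{h_*q}=h(F_q)$. If $h$ is anticonformal, $h_*q$ is the push-forward of $\bar q$.

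Fix curves $\gamma_1,\dots,\gamma_m$ on $S$ whose intersection numbers determine a measured foliation \cite[Expos\'e 6]{FLP12}. We use them to identify $\MF(X)$ with a cone in $\R^m$. Every curve is then an integer point, and the Hubbard--Masur homeomorphism becomes
\[
P_X:Q(X)\to\MF(X)\subset\R^m,\qquad P_X(q)=\bigl(i(F_q,\gamma_1),\dots,i(F_q,\gamma_m)\bigr).
\]
By continuity and homogeneity, the Euclidean norm, the hyperbolic length and $\sqrt{\Ext_X}$ are comparable on this cone. Hence Mirzakhani's counting theorem \cite{Mir08} gives, for each mapping class group orbit $A\subset V(X)$ and all large $L$,
\begin{equation}\label{eq:growth}
\#\{\alpha\in A:\Ext_X(\alpha)\leq L^2\}\asymp L^{d}.
\end{equation}
These comparisons are uniform for $X$ in a compact subset of $\mathcal T(S)$.

We shall use two standard properties of $F_q$. First, a closed geodesic of the flat metric $|q|$ in the class $\gamma$ has transverse measure $i(F_q,\gamma)$, and it can be chosen to consist of saddle connections. Second, an arc in the universal cover which avoids the zeros and is transverse to $F_q$ has the least transverse measure among paths with the same endpoints. Both can be found in \cite{Str84} and \cite[Expos\'e 5]{FLP12}.

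\subsection{Periods}

Let $Q^\circ(X)\subset Q(X)$ be the set of differentials with only simple zeros. Its complement $\Delta$ is an algebraic hypersurface. For $q\in Q^\circ(X)$, the equation $\theta^2=q$ defines a double cover $\Sigma_q\to X$ of genus $4g-3$, with a holomorphic $1$-form $\theta_q$ and a deck involution $\sigma$.

Let $H_q$ be the $(-1)$-eigenspace of $\sigma$ on $H^1(\Sigma_q;\R)$. It has dimension $d$, a rational structure, and a symplectic form $\omega(u,v)=\frac12\int u\wedge v$. It also has a Hodge decomposition $H_q\otimes\C=H^{1,0}_q\oplus H^{0,1}_q$. Define $J_q:H_q\to H_q$ by $J_q(\re\eta)=\im\eta$ for $\eta\in H_q^{1,0}$. Then $J_q^2=-1$, the operator $J_q$ depends real analytically on $q$, and $\omega(u,J_qv)$ is symmetric. In particular $J_q$ lies in the Lie algebra $\mathfrak{sp}(H_q)$.

The spaces $H_q$ form a local system. Over a ball in $Q^\circ(X)$, or over the universal cover of $Q^\circ(X)$, we identify them with one space $H$ and write
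\[
Z(q)=[\theta_q]=x(q)+iy(q),\qquad x(q),\,y(q)\in H.
\]

\begin{Lemma}\label{lem:periods}
The map $Z$ is holomorphic, and $dZ_q$ is an isomorphism from $Q(X)$ onto $H_q^{1,0}$. The map $x$ is a real analytic local coordinate. If we write $\|q\|=E(x)$ in this coordinate, then
\begin{equation}\label{eq:periods}
dy=J\,dx,\qquad E=\omega(x,y),\qquad dE(v)=2\omega(v,y).
\end{equation}
\end{Lemma}

\begin{proof}
Differentiating the periods of $\sqrt q$ gives $dZ_q(\phi)=[\phi/2\theta_q]$. The forms $\phi/\theta_q$ are holomorphic and anti-invariant, and they form a space of dimension $n=\dim H^{1,0}_q$. This proves the first two assertions and $dy=J\,dx$. The area of $\Sigma_q$ is $\int\re\theta_q\wedge\im\theta_q=2\|q\|$, so $E=\omega(x,y)$. Finally $y=Jx$, so $dE(v)=\omega(v,y)+\omega(x,Jv)=2\omega(v,y)$.
\end{proof}

A \emph{period chart} is an open ball in $Q^\circ(X)$ on which $x$ is injective.

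\begin{Lemma}\label{lem:linear}
Every non-empty open subset of $Q(X)$ contains a period chart on which $P_X=A\circ x$, where $A:H\to\R^m$ is an injective rational linear map.
\end{Lemma}

\begin{proof}
Start with any period chart $U$ in the open set. For $q\in U$, the preimage of a saddle connection is a closed loop in $\Sigma_q$. The transverse measure of the saddle connection is half the absolute value of $x(q)$ on this loop. Hence $P_X(q)=Ax(q)$ for some rational linear map $A$ depending on $q$. So countably many closed sets $\{P_X=A\circ x\}$ cover $U$, and by Baire's theorem one of them contains a ball. The corresponding $A$ is injective, since $P_X$ is injective and $x$ is open.
\end{proof}

\subsection{Monodromy}

Let $\Gamma\subset\Sp(H)$ be the monodromy group of the local system $H_q$ on $Q^\circ(X)$. This group is studied in detail in \cite{BS18,Bar18}. We need only the following fact, and include a proof by the usual Picard--Lefschetz argument. For $e\in H$, put $N_e(v)=\omega(v,e)e$.

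\begin{Lemma}\label{lem:dense}
The group $\Gamma$ is Zariski dense in $\Sp(H)$.
\end{Lemma}

\begin{proof}
If $\Gamma$ contains a transvection $1+tN_e$ with $t\neq0$, then $N_e$ lies in the Lie algebra of its Zariski closure. A Lie algebra which is generated by operators $N_e$ and acts irreducibly on $H$ equals $\mathfrak{sp}(H)$ \cite[Lemme 5.11]{Del74}. So it suffices to show that the transvections in $\Gamma$ act irreducibly.

Suppose $g\geq3$. Then $\Delta$ is the cone over the dual variety of the bicanonical curve. It is irreducible, and its general point has exactly one multiple zero, which is double. The meridians of $\Delta$ are conjugate and generate $\pi_1(Q^\circ(X))$. A meridian exchanges two zeros along an arc, and acts on $\Sigma_q$ by the Dehn twist about the preimage of that arc. Since $\sigma$ reverses this loop, the action on $H$ has the form $1+tN_e$ with $t\neq0$ and $e\in H$. Up to sign, these vectors $e$ form one $\Gamma$-orbit. The loop $e^{is}q$, $0\leq s\leq2\pi$, has monodromy $\sigma=-1$, so $\Gamma$ fixes no non-zero vector. Thus no non-zero vector is orthogonal to all the $e$, and they span $H$. A non-zero invariant subspace therefore contains one $e$, hence all of them, and equals $H$.

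Suppose $g=2$. Write $X$ as $w^2=f(\zeta)$ with $\deg f=6$. Then $q=p(\zeta)\,d\zeta^2/f(\zeta)$ with $\deg p\leq2$, and $H_q$ is the first cohomology of the genus three quotient $v^2=f(\zeta)p(\zeta)$ of $\Sigma_q$. Take $p=(\zeta-a)(\zeta-b)$, and join $a$ to the roots of $f$ by six arcs which avoid $b$ and meet only at $a$. Their preimages are loops $e_1,\dots,e_6$, any two of which cross once. Their intersection matrix is invertible modulo $2$, so they form a basis of $H$. Moving $a$ along the $j$-th arc, around its endpoint and back gives the square of the Dehn twist about $e_j$. A non-zero subspace invariant under these six transvections contains one $e_j$, and then all of them.
\end{proof}

\begin{Corollary}\label{cor:indep}
On every period chart, the $2d$ components of $x$ and $y$ are algebraically independent over $\R$. In particular, the values of $Z$ span $H\otimes\C$.
\end{Corollary}

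\begin{proof}
Suppose a polynomial $G(x,y)$ vanishes on the chart. By analytic continuation, $G(\gamma x,\gamma y)$ vanishes there for all $\gamma\in\Gamma$, and so for all $\gamma\in\Sp(H)$. The symplectic group is transitive on pairs of vectors with a given non-zero value of $\omega$, and $\omega(x,y)=\|q\|$ takes an interval of values. Hence $G$ vanishes on an open subset of $H\times H$.
\end{proof}

\subsection{Definable sets and integer points}

\emph{Definable} means definable, with real parameters, in the o-minimal structure $\R_{\mathrm{an},\exp}$ \cite{DM94}. \emph{Subanalytic} means globally subanalytic, that is, definable in $\R_{\mathrm{an}}$. A \emph{Nash} manifold or map is one that is both semialgebraic and real analytic. We refer to \cite{Dri98} for dimension, definable families and $C^1$ cell decomposition.

For $A\subset\C^N$, write $A(L)=A\cap\Z^N\cap[-L,L]^N$. We shall use the following three theorems.

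\begin{Theorem}[Comte--Lion--Rolin {\cite{CLR00}; see also \cite[Theorem 1.3]{CM11}}]\label{thm:CLR}
If $f(t,s)$ is subanalytic and is integrable in $s\in\R^k$ for every $t$, then $t\mapsto\int f(t,s)\,ds$ is definable.
\end{Theorem}

\begin{Theorem}[Pila--Wilkie {\cite[Proposition 6.2]{PW06}}]\label{thm:PW}
Let $\{A_t\}$ be a definable family of subsets of $\R^k$ of dimension less than $k$, and let $\eps>0$. There are $C,D$ such that, for all $t$ and $L\geq1$, the set $A_t(L)$ is covered by at most $CL^\eps$ algebraic hypersurfaces of degree at most $D$.
\end{Theorem}

In \cite{PW06} this is stated for rational points of bounded height in $(0,1)^k$. To obtain the form above, take $L$ to be an integer, apply $s\mapsto(s+2L)/4L$ to each coordinate, and regard $L$ as one more parameter of the family.

\begin{Theorem}[Pila {\cite{Pil95}}]\label{thm:Pila}
If $W\subset\C^N$ is an irreducible algebraic variety of dimension $k\geq1$ and degree $e$, then $\#W(L)\leq C\cdot L^{k-1+\frac1e+\eps}$ for $L\geq1$, where $C$ depends only on $N$, $e$ and $\eps$.
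\end{Theorem}

In particular $\#W(L)=O(L^{k+\eps})$, uniformly over varieties of dimension $k$ and bounded degree.

\section{General theory}

\subsection{A local version of Royden's theorem}\label{sub:local}

Royden \cite[Theorem 1]{Roy71} proved that every complex linear isometry of $Q(X)$ onto $Q(Y)$ has the form $\lambda h_*$, where $|\lambda|=1$ and $h:X\to Y$ is conformal. (In genus two this also follows from \cite{Mar03}, applied to the six-times punctured quotient spheres.) Our version assumes neither linearity in $q$ nor holomorphy, and the map need only be defined on a small ball.

\begin{Theorem}\label{thm:local}
Let $X$ and $Y$ have the same genus, let $U\subset Q^\circ(X)$ and $U'\subset Q^\circ(Y)$ be period charts, and let $c>0$. Suppose that $\Phi:U\to U'$ satisfies
\[
x'(\Phi(q))=Mx(q)+b,\qquad\|\Phi(q)\|=c\|q\|
\]
for all $q\in U$, where $M:H\to H'$ is a rational linear isomorphism and $b\in H'$. Then $\Phi=c\cdot h_*$ for some isomorphism $h:X\to Y$.
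\end{Theorem}

To continue $\Phi$ across $\Delta$ we need a lemma. Call $q\in Q(X)$ \emph{mild} if $q\neq0$ and all its zeros have order at most two.

\begin{Lemma}\label{lem:mild}
The differentials that are not mild form an algebraic subset of $Q(X)$ of codimension at least two. Every sufficiently small ball $O$ about a mild differential $q_0$ has the following properties.

\emph{(1)} Every loop in $O\cap Q^\circ(X)$ has unipotent monodromy.

\emph{(2)} There is an injective holomorphic map $\Psi:O\to\C^r$ each of whose components is, locally on $O\cap Q^\circ(X)$, a fixed linear functional of $Z$.
\end{Lemma}

\begin{proof}
If $g\geq3$, then by Riemann--Roch a triple zero at a given point imposes three independent conditions. Letting the point vary gives codimension at least two. If $g=2$, then in the notation of Lemma \ref{lem:dense} the polynomial $p$ must have a double root at a root of $f$. This gives six lines in $\C^3$.

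Choose disjoint small discs about the zeros of $q_0$. For $q$ in a small ball $O$ the zeros stay in these discs. So the parts $\Sigma_q^*$ of the double covers that lie over the complement of the discs form a topologically trivial family over $O$. For $q\in O\cap Q^\circ(X)$, the rest of $\Sigma_q$ consists of discs and annuli. The monodromy of a loop is thus a product of powers of Dehn twists about disjoint curves. This proves (1).

Let $\Psi(q)$ be the list of periods of $\theta_q$ over a basis of $H_1(\Sigma_q^*;\Z)$. It is holomorphic on $O$. Suppose that $d\Psi_{q_0}(\phi)=0$. On the normalization of the curve $\theta^2=q_0$, the form $\phi/\theta_{q_0}$ has at most simple poles, and these lie over the double zeros. All its periods on $\Sigma^*_{q_0}$ vanish, including its residues. So it is a holomorphic form without periods, and $\phi=0$. Hence $\Psi$ is an immersion at $q_0$, and (2) follows.
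\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:local}]
The map $\Phi$ is a real analytic open embedding, and $E'(Mx+b)=cE(x)$. We proceed in five steps.

\medskip
\textbf{First step: we may assume that $\Phi$ is holomorphic and $Z'\circ\Phi=MZ$.}

Write $x',y',J'$ for the values at $\Phi(q)$. Differentiating and using \eqref{eq:periods}, we get
\begin{equation}\label{eq:grad}
\omega'(Mv,y')=c\,\omega(v,y)\qquad\text{for all }v\in H.
\end{equation}
For $v=x+M^{-1}b$, the left side is $E'=c\,\omega(x,y)$. Thus $\omega(M^{-1}b,y)=0$ on $U$, and $b=0$ by Corollary \ref{cor:indep}.

Equation \eqref{eq:grad} also shows that $y'=MBy$ for a constant $B\in\mathrm{GL}(H)$. Differentiating again gives $J'M=MBJ$. Hence $(BJ)^2=-1$, that is,
\[
BJ_qB=J_q\qquad\text{for all }q\in U.
\]
By analytic continuation and Lemma \ref{lem:dense}, the same identity holds for every $\Sp(H)$-conjugate of $J_q$. These conjugates span a non-zero ideal of the simple Lie algebra $\mathfrak{sp}(H)$. Since the identity is linear in $J_q$, we get $BN_eB=N_e$ for every $e\in H$. Comparing images, we see that $B$ preserves every line. So $B$ is a scalar, and $B=\pm1$.

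Replacing $Y$ by its mirror image and $q'$ by $\overline{q'}$ preserves $x'$ and the norm, and changes the sign of $y'$. We may therefore assume $B=1$. Then $Z'\circ\Phi=MZ$, and $\Phi$ is holomorphic because $Z'$ is a holomorphic immersion. Moreover $J'M=MJ$, so $M$ is an isomorphism of rational Hodge structures $H_q\to H'_{\Phi(q)}$ for every $q\in U$.

\medskip
\textbf{Second step: $\Phi$ is an algebraic function.}

Consider the abelian variety $\mathcal P_q=\mathrm{Jac}(\Sigma_q)/(1+\sigma)\mathrm{Jac}(\Sigma_q)$. Its first cohomology is $H_q$, and $\theta_q$ is a holomorphic $1$-form on it. For $q\in Q^\circ(X)$ and $q'\in Q^\circ(Y)$, write $q\sim q'$ if there are an isogeny $f:\mathcal P_{q'}\to\mathcal P_q$ and a positive integer $l$ with $f^*\theta_q=l\,\theta_{q'}$. An integer multiple of $M$ is induced by an isogeny, so $q\sim\Phi(q)$ for all $q\in U$.

For a given $q$ there are only countably many $q'$ with $q\sim q'$. Indeed, the periods of $\theta_{q'}$ lie in the $\Q$-span of those of $\theta_q$, and $Q^\circ(Y)$ is covered by countably many period charts.

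Let $K\subset\C$ be a countable field over which the algebraic curves $X$ and $Y$ are defined. Take coordinates on $Q(X)$ and $Q(Y)$ from bases defined over $K$. The construction of $(\mathcal P_q,\theta_q)$ is algebraic, so every field automorphism of $\C$ over $K$ preserves the relation $\sim$. Consequently each coordinate $\Phi_j(q)$ has a countable orbit under $\mathrm{Aut}(\C/K(q))$, and is therefore algebraic over $K(q)$.

It follows that $U$ is covered by the countably many closed sets $\{q:G(q,\Phi_j(q))=0\}$, where $G$ is a non-zero polynomial over $K$. By Baire's theorem and the identity theorem, one of these sets is all of $U$. So each $\Phi_j$ is an algebraic function.

\medskip
\textbf{Third step: $\Phi$ extends to a finite correspondence.}

Let $W\subset Q(X)\times Q(Y)$ be the Zariski closure of the graph of $\Phi$, with projections $\pi_1,\pi_2$. It is irreducible of dimension $n$, and both projections are dominant. Choose an algebraic hypersurface $\mathcal D\supset\Delta$ in $Q(X)$ such that
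\[
\pi_1:W^\circ=W-\pi_1^{-1}(\mathcal D)\longrightarrow Q(X)-\mathcal D
\]
is a finite unbranched covering and $\pi_2(W^\circ)\subset Q^\circ(Y)$. The manifold $W^\circ$ is connected and dense in $W$. The local sections of the covering, composed with $\pi_2$, are thus the analytic continuations of $\Phi$. We call them \emph{branches}.

By analytic continuation, every branch $\Phi_0$ satisfies $\|\Phi_0(q)\|=c\|q\|$, and $Z'\circ\Phi_0$ is a constant linear function of $Z$. By continuity, $\|q'\|=c\|q\|$ on all of $W$. Therefore $\pi_1$ and $\pi_2$ are proper. Their fibres are compact affine varieties, so they are finite.

\medskip
\textbf{Fourth step: there is only one branch.}

The meridians of $\mathcal D$ normally generate the fundamental group of $Q(X)-\mathcal D$. It therefore suffices to show that a meridian of each component of $\mathcal D$ fixes every branch.

Since $\pi_2$ has finite fibres, Lemma \ref{lem:mild} shows that the points $(q,q')\in W$ with $q'$ not mild form a variety of dimension at most $n-2$. So each component of $\mathcal D$ contains a smooth point $q_0$ of $\mathcal D$ such that $q_0$ and all the finitely many $q_0'$ with $(q_0,q_0')\in W$ are mild. Choose disjoint balls about these $q_0'$ as in Lemma \ref{lem:mild}. Take a very small meridian about $q_0$. Its monodromy $T$ on $H$ is unipotent.

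Let $\Phi_0$ be a branch at the base point of the meridian, and let $\Phi_j$ now denote its continuation after $j$ turns. Then $\Phi_k=\Phi_0$ for some $k\geq1$. Since $\pi_1$ is proper, the whole continuation takes values in a single one of the chosen balls. Let $\Psi'$ be the injective map on this ball given by Lemma \ref{lem:mild}, and let $\psi$ be a component of $\Psi'$. Near the base point we have $\psi\circ\Phi_0=\mu(Z)$ for a linear functional $\mu$. Since $\psi$ is single-valued on the ball, continuation gives
\[
\psi\circ\Phi_j=\mu(T^jZ).
\]
Taking $j=k$ and using Corollary \ref{cor:indep}, we obtain $\mu(T^k-1)=0$. As $T$ is unipotent, $1+T+\dots+T^{k-1}$ is invertible, and so $\mu(T-1)=0$. Thus $\Psi'\circ\Phi_1=\Psi'\circ\Phi_0$, which gives $\Phi_1=\Phi_0$.

\medskip
\textbf{Fifth step: conclusion.}

We have shown that $\Phi$ extends holomorphically to $Q(X)-\mathcal D$, with $\|\Phi(q)\|=c\|q\|$. By Riemann's extension theorem it extends to $Q(X)$, and by Liouville's theorem it is linear. Royden's theorem now gives $\Phi=c\lambda h_*$, with $h$ conformal and $|\lambda|=1$.

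Lifting $h$ to the double covers, we get $Z'\circ\Phi=\sqrt{c\lambda}\,M_hZ$ on $U$, where $M_h:H\to H'$ is a real isomorphism. Corollary \ref{cor:indep} gives $M=\sqrt{c\lambda}\,M_h$. Hence $\sqrt{c\lambda}$ is real, and $\lambda=1$.
\end{proof}

\subsection{Definability of extremal length}\label{sub:tame}

Let $\mathcal K$ be a small closed ball in a real analytic chart of $\mathcal T(S)$. For $X$ near $\mathcal K$, write $X=\D/\rho_X(\pi_1S)$, where the Fuchsian representation $\rho_X$ is real analytic in $X$. Choose a basis of $Q(X)$ whose lifts $q_j(X,z)\,dz^2$ to the unit disc $\D$ are real analytic in $(X,z)$. Poincar\'e series provide such a basis; compare \cite{Ber61}. The pairs $(X,q)$ with $X\in\mathcal K$ are then parametrized by $\mathcal K\times\C^n$.

\begin{Proposition}\label{prop:tame}
The maps $(X,q)\mapsto\|q\|$ and $(X,q)\mapsto P_X(q)$ are definable on $\mathcal K\times\C^n$.
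\end{Proposition}

\begin{proof}
For $X\in\mathcal K$, the Dirichlet domain centred at $0$ lies in a fixed compact disc and is cut out by a fixed finite subset of $\pi_1S$. So $\|q\|$ is the integral of a subanalytic function, and Theorem \ref{thm:CLR} applies.

It remains to treat $i(F_q,\gamma)$ for a fixed curve $\gamma$. By homogeneity and compactness, we may let $(X,q)$ vary in a small closed ball $\mathcal B$ on which $q\neq0$. We may also assume that there is $z_0\in\D$ with $q(z_0)\neq0$ throughout $\mathcal B$. We drop $X$ from the notation. For $a,b\in\D$, let $\delta_q(a,b)$ be the infimum of the transverse measures of paths from $a$ to $b$. This is a continuous pseudometric.

\emph{Reduction to a compact disc.} The flat length of $\gamma$ is bounded on $\mathcal B$. On the other hand, paths of hyperbolic diameter at least one in $\D$ have flat length bounded away from zero. Indeed, a hyperbolic unit ball contains a bounded number of zeros, and outside small discs about the zeros the flat metric dominates a fixed multiple of the hyperbolic one. So one period of a lifted flat geodesic in the class $\gamma$ has bounded hyperbolic diameter. Consequently there are a closed round disc $\D_0\subset\D$ containing $z_0$ and a finite set $G$ of conjugates of $\gamma$ in $\pi_1S$ with the following property. For each $q\in\mathcal B$, some path in $\D_0$ has transverse measure $i(F_q,\gamma)$ and joins a point $a$ to $\rho_X(\gamma')a$, where $\gamma'\in G$.

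\emph{Cells on which $\delta_q$ is explicit.} Let $\Omega_q$ be the set of $z\in\D_0$ such that $q$ has no zero on the Euclidean segment $[z_0,z]$. It is dense in $\D_0$. Choose $\sqrt{q(z_0)}$ continuously on $\mathcal B$ and continue it along these segments. The resulting function $\sqrt{q(z)}$ is continuous on $\{(q,z):z\in\Omega_q\}$. Its graph is a union of connected components of the subanalytic set $\{(q,z,w):z\in\Omega_q,\ w^2=q(z)\}$, so it is subanalytic. By Theorem \ref{thm:CLR}, the function
\[
u_q(z)=\re\int_{[z_0,z]}\sqrt q
\]
is definable in $(q,z)$.

Decompose the graph of $u$ into finitely many $C^1$ cells, say $r$ of them. We order the coordinates with the parameters first, then the value of $u$, then $z$. For fixed $q$, the fibres of the cells project to a partition of $\Omega_q$ into at most $r$ \emph{pieces}. Each non-empty fibre is $C^1$ diffeomorphic to the product of a point or an interval with an open cube, by a map whose first coordinate is $u$. So two points $a,b$ of one piece are joined by a $C^1$ arc in $\Omega_q$ along which $u_q$ is affine. This arc lies in a leaf of $F_q$ or is transverse to $F_q$. In both cases
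\[
\delta_q(a,b)=|u_q(a)-u_q(b)|.
\]
Let $R_q$ be the closure of the set of triples $(a,b,|u_q(a)-u_q(b)|)$ with $a,b$ in a common piece. The family $\{R_q\}$ is definable. By continuity, $R_q$ consists of the triples $(a,b,\delta_q(a,b))$ with $a,b$ in the closure of a common piece.

\emph{A formula for the intersection number.} We claim that $i(F_q,\gamma)$ is the minimum of $t_1+\dots+t_r$ over all $a_0,\dots,a_r$ and $t_1,\dots,t_r$ such that
\[
(a_{j-1},a_j,t_j)\in R_q\quad(1\leq j\leq r),\qquad a_r\in\rho_X(G)\,a_0.
\]
Every such sum is at least $\delta_q(a_0,a_r)\geq i(F_q,\gamma)$. Conversely, take the path in $\D_0$ found above, and let $a_0$ be its initial point. The closures of the pieces cover $\D_0$. So, if we have reached $a_{j-1}$ before the end of the path, some closure contains $a_{j-1}$ and is also visited at a later time. Let $a_j$ be the point of the last visit to this closure. No closure is used twice, so we reach the end in at most $r$ steps. Repeating the last point if necessary, we get a chain whose sum is at most the transverse measure of the path. This proves the claim, and the minimum is a definable function of $q$.
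\end{proof}

\subsection{Counting coincidences}\label{sub:count}

We first put the induction of Pila and Wilkie into a convenient form. Below, $\dim$ denotes the real dimension of a definable set.

\begin{Lemma}\label{lem:cover}
Let $\{A_t\}$ be a definable family of subsets of $\R^N$, and let $\eps>0$. There are $C,D$ such that, for all $t$ and $L\geq1$, the set $A_t(L)$ is covered by at most $CL^\eps$ irreducible varieties $W\subset\C^N$ of degree at most $D$ satisfying
\begin{equation}\label{eq:full}
\dim(W\cap A_t)=\dim_\C W.
\end{equation}
\end{Lemma}

\begin{proof}
Start with the cover $\{\C^N\}$, and discard at each stage the varieties that miss $A_t$. Let $W$ be a member of the current cover for which \eqref{eq:full} fails, and put $k=\dim_\C W$. Then $k\geq1$ and $\dim(W\cap A_t)<k$. Choose a coordinate projection $\pi:\C^N\to\C^k$ that is dominant on $W$.

A variety of bounded degree is defined by a bounded number of polynomials of bounded degree. So the sets $\pi(W\cap A_t)$ belong to a fixed definable family of subsets of $\R^k$ of dimension less than $k$. By Theorem \ref{thm:PW}, their integer points in $[-L,L]^k$ lie on $O(L^{\eps/N})$ hypersurfaces of bounded degree. Replace $W$ by the irreducible components of its intersections with the preimages of these hypersurfaces. The components have dimension less than $k$, and B\'ezout's theorem bounds their degrees and their number for each hypersurface. The process stops after at most $N$ rounds.
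\end{proof}

Now let $X$ have genus $g$, let $Y$ have genus $g'\leq g$, and let $c>0$. Define the set of unexplained coincidences
\[
\mathcal C=\bigl\{(P_X(q),P_Y(q')):\|q'\|=c\|q\|,\ q'\neq c\,h_*q\text{ for every isomorphism }h\bigr\}.
\]
It lies in $\R^m\times\R^{m'}$, and we write $\pi_1,\pi_2$ for the two projections. There are at most $168(g-1)$ isomorphisms $h:X\to Y$, and we may treat the matrices of the real linear maps $h_*$ as extra parameters. Proposition \ref{prop:tame} then shows that, as $X$ and $Y$ vary in compact subsets of their Teichm\"uller spaces, the sets $\mathcal C$ belong to one definable family.

\begin{Proposition}\label{prop:pieces}
Let $W$ be an irreducible complex variety with $\dim(W\cap\mathcal C)=\dim_\C W$. Then one of the following holds.

\emph{(1)} The Zariski closure of $\pi_1(W)$ has dimension less than $d$.

\emph{(2)} $W$ has dimension $d$ and is not an affine subspace defined over $\Q$.
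\end{Proposition}

\begin{proof}
Put $k=\dim_\C W$ and stratify the real points of $W$ into Nash manifolds. The definable set $W\cap\mathcal C$ has interior in a stratum of dimension $k$. So it contains a connected Nash manifold $\mathcal N$ of dimension $k$. Every non-empty open subset of $\mathcal N$ is Zariski dense in $W$, and we shrink $\mathcal N$ freely. In particular we assume that $\pi_1$ and $\pi_2$ have constant rank on $\mathcal N$.

The rank of $\pi_1$ is the dimension of the Zariski closure of $\pi_1(W)$. It is at most $d$, since $\pi_1(\mathcal N)\subset\MF(X)$. Assume that (1) fails, so that the rank is $d$. By invariance of domain, $\pi_1:\mathcal N\to\MF(X)$ is open. By Lemma \ref{lem:linear}, we may assume that its image lies in $P_X(U)$, where $U$ is a period chart on which $P_X=A\circ x$. Then $x=A^{-1}\pi_1$ is a Nash submersion from $\mathcal N$ to $H$.

We claim that $\pi_2$ is an immersion on $\mathcal N$. Otherwise there is, locally, a nowhere zero Nash vector field $\eta$ on $\mathcal N$ with $d\pi_2(\eta)=0$. Since $\mathcal N$ is a submanifold of the product, $dx(\eta)\neq0$. Along an integral curve of $\eta$ the point of $\MF(Y)$ is constant, and hence so is $E(x)$. Let $s$ be a local Nash section of $x$, and put $\xi=dx(\eta)\circ s$. Then \eqref{eq:periods} gives
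\[
\omega(\xi(x),y)=0
\]
on an open subset of $U$. This is a non-trivial linear relation among the components of $y$, with coefficients algebraic over $\R(x)$. It contradicts Corollary \ref{cor:indep}, and the claim follows.

Therefore $d\leq k\leq6g'-6\leq d$. So $g'=g$ and $k=d$, and both projections are local homeomorphisms from $\mathcal N$ to the spaces of measured foliations. Applying Lemma \ref{lem:linear} to $Y$, we may assume that $\pi_2(\mathcal N)\subset P_Y(U')$, where $P_Y=A'\circ x'$ on the period chart $U'$.

Suppose that $W$ is an affine subspace defined over $\Q$. Since $A$ and $A'$ are rational, $\mathcal N$ is then an open part of a graph $x'=Mx+b$, where $M$ is a rational linear isomorphism. On a smaller period chart this defines a map $\Phi$ as in Theorem \ref{thm:local}. Hence $q'=c\,h_*q$ on an open part of $\mathcal N$, for some isomorphism $h$. This contradicts $\mathcal N\subset\mathcal C$, so (2) holds.
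\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main2}]
Choose markings so that $X$ and $Y$ lie in fixed compact subsets of their Teichm\"uller spaces. All constants below are uniform on these sets.

Let $\alpha$ be accidental with $\Ext_X(\alpha)\leq L^2$, and let $\beta$ be a curve witnessing this. Write $\alpha=P_X(q)$ and $\beta=P_Y(q')$. If $q'=c\,h_*q$, then $\beta=\sqrt c\,h(\alpha)$ in $\MF(Y)$. This forces $\beta=h(\alpha)$, because distinct curves are not proportional, and so it is excluded. Thus $(\alpha,\beta)\in\mathcal C(C_0L)$ for a constant $C_0\geq1$.

By Lemma \ref{lem:cover}, the set $\mathcal C(C_0L)$ is covered by $O(L^{\eps/2})$ varieties $W$ of bounded degree to which Proposition \ref{prop:pieces} applies. It suffices to show that for each of them
\[
\#\pi_1\bigl(W(C_0L)\bigr)=O(L^{d-\frac12+\frac\eps2}).
\]
In case (1), apply Theorem \ref{thm:Pila} to the Zariski closure of $\pi_1(W)$. It has bounded degree and dimension at most $d-1$. In case (2), if $W$ has degree at least two, apply the same theorem to $W$. If $W$ has degree one, it is an affine subspace of dimension $d$ that is not defined over $\Q$. Its integer points then lie in an affine subspace of dimension at most $d-1$, and the estimate holds again.
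\end{proof}

\section{Applications to extremal length spectra}\label{sec:app}

\subsection{Proof of Theorem \ref{thm:main1}}

Suppose that $\E(X)=\E(Y)$. By symmetry we may assume that the genus of $Y$ is at most that of $X$. If the surfaces were not isomorphic, every curve on $X$ would be accidental for $c=1$. Theorem \ref{thm:main2} with $\eps=\frac14$ would then contradict \eqref{eq:growth}.

For the second assertion take $R\geq\delta$, so that $\min\E(Y)\geq\delta$ as well. A curve of hyperbolic length $\ell$ has extremal length at most $\frac12\ell e^{\ell/2}$ \cite{Mas85}. So, by Mumford's compactness theorem \cite{Mum71}, $X$ and $Y$ lie in a compact subset of moduli space that depends only on $g$ and $\delta$. If they are not isomorphic, every curve on $X$ of extremal length at most $R=L^2$ is accidental. For large $L$, Theorem \ref{thm:main2} and \eqref{eq:growth} give
\[
L^{d}\leq C(g,\delta)\cdot L^{d-\frac14}.
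\]
This fails once $R$ is large enough in terms of $g$ and $\delta$.\qed

\subsection{Proof of Corollary \ref{cor:main}}

(1) By Theorem \ref{thm:main2} with $\eps$ small, some $\alpha\in A$ is not accidental. By assumption there is $\beta\in V(Y)$ with $\Ext_Y(\beta)=c\cdot\Ext_X(\alpha)$. So an isomorphism takes $\alpha$ to $\beta$, and $c=1$.

(2) Given two surfaces with proportional sets, call one of largest genus $X$. By \eqref{eq:growth}, part (1) applies to its non-separating curves, and also to its separating curves.

(3) This is Theorem \ref{thm:main2} with $Y=X$ and $c=1$.\qed

\subsection{Accidental curves do occur}

\begin{Example}\label{ex:covers}
Let $X_0$ have genus $g_0\geq2$ and a unique shortest hyperbolic geodesic $\gamma_0$, which is non-separating. Choose non-zero classes $a,b\in H^1(X_0;\Z/2)$ with $a(\gamma_0)=0$ and $b(\gamma_0)=1$. Let $X$ and $Y$ be the corresponding double covers, of genus $g=2g_0-1$. Their hyperbolic systoles differ, so they are not isomorphic.

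A curve $\gamma$ with $a(\gamma)=b(\gamma)=1$ has connected preimage in both covers. Pulling back its quadratic differential shows that both preimages have extremal length $2\,\Ext_{X_0}(\gamma)$. These curves $\gamma$ form a non-empty set invariant under a finite index subgroup of the mapping class group. By \eqref{eq:growth}, the number of accidental curves on $X$ for $c=1$ is therefore at least a constant times $L^{6g_0-6}=L^{3g-3}$.

So in odd genus the exponent in Theorem \ref{thm:main2} cannot be lowered below $3g-3$. The pair $(X_0,X)$ with $c=2$ shows that the assumption on the genera cannot be dropped from that theorem.
\end{Example}

\section{Conclusion}

The extremal length function on the curve complex can be forgotten in two complementary ways. One may keep the curves and only compare their lengths, as in \cite{TY25}, or keep the lengths and discard the curves. By Theorem \ref{thm:main1}, the surface survives the second operation as well as the first.

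Our argument leaves three questions. First, it gives no explicit value for $R(g,\delta)$, since the constants in Theorem \ref{thm:PW} are not effective for general definable families. Second, there is a gap between the exponent in Theorem \ref{thm:main2} and that in Example \ref{ex:covers}. Third, suppose that $X$ has genus at least three, that $Y$ has larger genus, and that $c\cdot\Ext_X(\alpha)\in\E(Y)$ for a positive proportion of the curves $\alpha$. Must there be a non-constant holomorphic or antiholomorphic map $Y\to X$? A positive answer would say that the extremal length spectrum detects branched coverings as well as isomorphisms.

\end{document}
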